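\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title{Odd Khovanov homology from horizontal Hilbert schemes}
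\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realise odd Khovanov homology, over the integers, as the Floer cohomology of two closed exact Lagrangian submanifolds of a smooth affine variety. The variety is the horizontal Hilbert scheme of $n$ points on the $d$-dimensional Milnor fibre of type $A_{2n-1}$. The Lagrangians are products of $d$-spheres, read off from an $n$-bridge diagram. For $d=2$ this is the setting of Seidel and Smith. We prove that for $d\ge 2n+2$ the Floer cohomology is odd Khovanov homology if $d$ is odd, and ordinary Khovanov homology if $d$ is even. For large $d$ the Maslov grading recovers the relative bigrading.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Summary}
We give a symplectic construction of odd Khovanov homology. The argument has three stages.
\begin{itemize}
\item A bridge diagram of a link determines two Lagrangian products of spheres in the horizontal Hilbert scheme of a Milnor fibre of any dimension $d\ge2$ (Sections \ref{s:stein}--\ref{s:hilb}).
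\item An explicit model for two arcs shows that these Lagrangians are invariant under slides, and satisfy a skein exact triangle over $\ZZ$ (Section \ref{s:four}).
\item For large $d$ these two properties determine the Floer complex. It is a cube of resolutions, whose signs are those of odd Khovanov homology when $d$ is odd (Sections \ref{s:arc}--\ref{s:cube}).
\end{itemize}

\subsection{Context}
The Jones polynomial is categorified both by Khovanov homology $Kh$ \cite{Kh00} and by the odd Khovanov homology $Kh_{\odd}$ of Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}. The two agree modulo $2$ and differ over $\mathbb{Q}$.

The even theory has symplectic models. Seidel and Smith \cite{SS06} defined a link invariant by Floer cohomology in a nilpotent slice, which Manolescu \cite{Man} identified with an open subset of the Hilbert scheme of a surface. Abouzaid and Smith \cite{AS16,AS19} proved that this invariant is $Kh$ in characteristic zero. LePage and Shende \cite{LS} identified Aganagi\'c's invariant, defined in a Fukaya--Seidel category, with $Kh$.

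The existence of a symplectic analogue of the odd theory is one of the outstanding problems listed by Abouzaid in \cite{Ab1}. A conjectural approach of Abouzaid and Smith was announced in \cite{Ab2}. As far as we know, the problem has remained open. Odd Khovanov homology does occur in gauge theory, as a page of spectral sequences for the branched double cover \cite{Sca,Dae,QY}.

There are hints that the parity of a dimension should matter. Eberhardt, Naisse and Wilbert \cite{ENW} build odd arc algebras from real Springer fibres, where circles replace $2$-spheres. Sarkar, Scaduto and Stoffregen \cite{SSS} construct a sequence of spectra whose cohomology alternates between the two theories. Higher-dimensional Milnor fibres were used by Yuan \cite{Yuan}, following Colin, Honda and Tian \cite{CHT}, to define a link invariant by counting curves of all genera. Yuan conjectured that his invariant is even Khovanov homology, and asked for a smooth space to take the place of the nilpotent slice in higher dimensions. We use such a space, but we do not compare our groups with his.

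Our starting point is the method of Mak and Smith \cite{MS}. They treat Lagrangians in the Seidel--Smith space as tuples of Lagrangians lying over disjoint arcs. They prove slide isomorphisms and exact triangles for one or two arcs in a disc, extend them by adjoining the remaining arcs, and then work with generators whose endomorphism algebra is formal. None of this uses Lie theory, and we carry it out when the surface is replaced by a variety of dimension $d$. Where they localise to a disc by counting branched covers, we use holomorphic convexity, which works over $\ZZ$ and for every $d$. The passage from formality and an exact triangle to a cube of resolutions follows the plan of \cite{AS19}.

\subsection{Main result}
Fix $d\ge2$ and a monic polynomial $P$ of degree $2n$ with simple roots. Write $b\cdot b=\sum b_k^2$, and let
\[
E=\{(b,t)\in\CC^d\times\CC \mid b\cdot b+P(t)=0\}
\]
be the $d$-dimensional Milnor fibre of type $A_{2n-1}$. Its \emph{horizontal Hilbert scheme} $Y(P)$ parametrises the length $n$ subschemes of $E$ which are embedded in $\CC$ by the function $t$. (Such spaces go back to Atiyah and Hitchin \cite{AH}.) It is a smooth affine variety of dimension $dn$.

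A \emph{matching} $\gamma$ is a set of $n$ disjoint smooth arcs in $\CC$ joining the roots of $P$ in pairs. Each arc carries a Lagrangian sphere in $E$, and the product of these spheres is a submanifold $L_\gamma\cong(S^d)^n$ of $Y(P)$. For two matchings $\gamma,\gamma'$ there is an exact K\"ahler form making $L_\gamma$ and $L_{\gamma'}$ Lagrangian, and their Floer cohomology is independent of that choice (Lemmas \ref{l:deform} and \ref{l:common}). The pair is also an $n$-bridge diagram of a link $\kappa(\gamma,\gamma')$, in which the arcs of $\gamma'$ pass over those of $\gamma$. Every link arises in this way.

\begin{theorem}\label{t:main}
Let $\kappa=\kappa(\gamma,\gamma')$, with any orientation, and let $d\ge 2n+2$. There is a constant $k_0\in\frac12\ZZ$ such that, for all $k$,
\[
HF^k(L_\gamma,L_{\gamma'};\ZZ)\ \cong\ \bigoplus_{i-dj/2\,=\,k+k_0}
\begin{cases}
Kh^{i,j}_{\odd}(\kappa;\ZZ) & \text{if $d$ is odd},\\
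Kh^{i,j}(\kappa;\ZZ) & \text{if $d$ is even}.
\end{cases}
\]
\end{theorem}

Here $i$ is the homological and $j$ the quantum grading. The constant $k_0$ reflects the choice of gradings on the Lagrangians. The bound on $d$ does not involve the number of crossings, so one Stein manifold serves for all $n$-bridge links.

\begin{remark}
The hypothesis $d\ge2n+2$ enters only through Lemma \ref{l:formal}, where it gives formality for degree reasons. We do not know whether the theorem holds for $3\le d\le 2n+1$. We also make no claim about $d=2$, which is the case of \cite{SS06}.
\end{remark}

\begin{example}
For the $2$-bridge diagram of the trefoil, the model of Section \ref{s:four} gives Lagrangians meeting cleanly along $S^d$ and along the unit tangent bundle of $S^d$. The total cohomology of this intersection is $\ZZ^6$ for odd $d$ and $\ZZ^4\oplus\ZZ/2$ for even $d$. These are the odd and the even Khovanov homology of the trefoil. The difference comes from the Euler class of $S^d$.
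\end{example}

\subsection{Consequences}
The quantum gradings of a link all have the same parity. So a difference of Floer degrees determines the differences of both $i$ and $j$, provided the difference of $i$ is less than $d/2$ in absolute value.

\begin{corollary}
Fix a bridge diagram of $\kappa$. For each sufficiently large odd $d$, the relatively graded group $HF^*(L_\gamma,L_{\gamma'};\ZZ)$ determines $Kh_{\odd}(\kappa;\ZZ)$ as a relatively bigraded group. The same holds for even $d$ and $Kh(\kappa;\ZZ)$.
\end{corollary}

Put $\gamma$ and $\gamma'$ in general position. Let $m_{kl}$ be the number of common endpoints of the arcs $\gamma_k$ and $\gamma'_l$, plus twice the number of their crossings. The corresponding spheres meet cleanly, in a point over each common endpoint and in a copy of $S^{d-1}$ over each crossing. Perturbing $L_\gamma\cap L_{\gamma'}$ by a perfect Morse function gives the following; compare \cite{Man,DW}.

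\begin{corollary}
$Kh_{\odd}(\kappa;\ZZ)$ is the cohomology of a complex of free abelian groups whose total rank is the permanent of the matrix $(m_{kl})$.
\end{corollary}

\subsection{Outline of the paper}
Section \ref{s:stein} shows how to change K\"ahler forms, and how to pass to open subsets, without changing Floer theory. Section \ref{s:hilb} describes $Y(P)$. Section \ref{s:four} proves slide invariance and the exact triangle. Section \ref{s:arc} computes the category of crossingless matchings, and Section \ref{s:braid} computes the action of half twists on it. Section \ref{s:cube} identifies the resulting cube, including its signs. For $n=1$ both sides of the theorem are $H^*(S^d)$, so we assume $n\ge2$.

\section{Fukaya categories of Stein manifolds}\label{s:stein}

\subsection{Conventions}
A \emph{potential} on a Stein manifold $Y$ is a smooth, exhausting, strictly plurisubharmonic function $\phi$. It defines a Liouville form $-d\phi\circ J$ and a K\"ahler form. Our Stein manifolds carry holomorphic volume forms. Our Lagrangians are closed, simply connected and spin. They are therefore exact, with a unique spin structure and a grading which is unique up to shift.

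A finite collection of Lagrangians spans an $A_\infty$-category over $\ZZ$, defined as in \cite[Part II]{Sei} inside a regular sublevel set of $\phi$ which contains them. We use three standard facts.
\begin{enumerate}
\item[(F1)] The category is unchanged on passing to a Liouville subdomain which contains the Lagrangians \cite[Lemma 7.5]{Sei}, \cite[Lemma 7.2]{ASe}.
\item[(F2)] A smooth path of Liouville domains, with smooth paths of closed exact Lagrangians in them, induces a quasi-isomorphism between the categories at its ends. This follows from \cite[Proposition 11.8]{CE} and Hamiltonian invariance.
\item[(F3)] $HF^*(L,L)=H^*(L)$ as rings, compatibly with (F1) and (F2). A class $x\in H^*(Y)$ defines a Hochschild cocycle $CO(x)$, whose length zero term at $L$ represents $x|_L$; see for instance \cite[Section 3]{AS16}. In particular, $H^*(Y)$ acts graded centrally on Floer cohomology.
\end{enumerate}
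Floer complexes are finitely generated and free over $\ZZ$. So quasi-isomorphisms are invertible up to homotopy, and minimal models exist when the cohomology is free. We write $\Tw$ for twisted complexes.

\subsection{Changing the potential}
Call a closed, simply connected, spin submanifold of $Y$ \emph{admissible} if it is Lagrangian for some potential.

We also consider smooth families $Y_s$, $s\in[0,1]$, of closed complex submanifolds of some $\CC^N$. A smooth family $L_s\subset Y_s$ is \emph{admissible} if it is Lagrangian for a smooth family of potentials which is proper on the total space. The potentials for which a given submanifold is Lagrangian form a convex set, so admissibility can be checked locally in $s$.

\begin{lemma}\label{l:deform}
Admissible submanifolds $L^1,\dots,L^k$ of $Y$ span an $A_\infty$-category which is well defined up to quasi-isomorphism, compatibly with passing to subcollections. It is the usual one if they are Lagrangian for a common potential. Admissible families $L^j_s\subset Y_s$ induce a quasi-isomorphism between the categories at $s=0$ and $s=1$, which acts on $HF^*(L^j_s,L^j_s)=H^*(L^j_s)$ by the isotopy.
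\end{lemma}

\begin{proof}
Choose potentials $\phi^j$ and $\bar\phi^j$ such that $L^j$ is Lagrangian for $\phi^j$, and $\phi=\phi^j+\bar\phi^j$ is independent of $j$. For example, take $\phi=2\sum_j\phi^j$. The Moser vector field of the path $\phi^j+\tau\bar\phi^j$ is minus the gradient of $\bar\phi^j$, for the K\"ahler metric at time $\tau$. It decreases an exhausting function, so its flow exists for $\tau\in[0,1]$. The flow carries $L^j$ to a Lagrangian for $\phi$, and we take the category spanned by these Lagrangians.

The construction depends smoothly on parameters. In a one-parameter family of data we can choose, locally in the parameter, a common regular value of $\phi$ lying above all the Lagrangians. Then (F1) and (F2) show that the category is locally constant. This proves the statement about families. It also proves independence of the choices, which form a convex set.

If $\phi$ is a common potential, take $\phi^j=\bar\phi^j=\phi/2$. The flow is then the backward Liouville flow, which moves each $L^j$ by a Lagrangian isotopy.
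\end{proof}

In particular, two admissible families which coincide at one end give isomorphic objects, up to shift, at the other end.

\subsection{Locality}
An open set $\Omega\subset Y$ is \emph{Runge} if it contains the holomorphically convex hull in $Y$ of each of its compact subsets. Such a set is Stein. Products and holomorphic preimages of Runge sets are Runge. By the Oka--Weil theorem, hulls in $\Omega$ and in $Y$ agree, so the notion is transitive. By a \emph{disc} we mean a bounded simply connected domain in $\CC$; discs are Runge.

\begin{lemma}\label{l:extend}
Let $C\subset\CC^N$ be compact and polynomially convex. Let $\phi$ be a smooth function near $C$ which is strictly plurisubharmonic on each $Y_s$. Then there is a smooth exhausting function on $\CC^N$ which equals $\phi$ near $C$ and restricts to a potential on each $Y_s$.
\end{lemma}

\begin{proof}
Let $O$ be a neighbourhood of $C$ which is relatively compact in the domain of $\phi$. By \cite[Theorem 2.6.11]{Hor}, there is a potential $\rho$ on $\CC^N$ which is negative on $C$ and positive outside $O$. For large $c$, take a regularised maximum of $\phi$ and $c\rho$ on $O$, and $c\rho$ elsewhere.
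\end{proof}

\begin{lemma}\label{l:local}
Let $\Omega\subset Y$ be Runge. Let $L^1,\dots,L^k\subset\Omega$ be Lagrangian for a smooth strictly plurisubharmonic function $\phi$ on $\Omega$. Then they are admissible in both $\Omega$ and $Y$, and they span quasi-isomorphic categories there.
\end{lemma}

\begin{proof}
Add to $\phi$ a rapidly increasing convex function of a potential on $\Omega$, chosen to vanish near the $L^j$. This makes $\phi$ a potential on $\Omega$. Let $U$ be a regular sublevel set containing the $L^j$. Embed $Y$ in $\CC^N$, and apply Lemma \ref{l:extend} to the hull of $U$. This exhibits $U$ as a Liouville subdomain for a potential on $Y$, and (F1) applies.
\end{proof}

\section{Horizontal Hilbert schemes}\label{s:hilb}

\subsection{Equations}
Let $\bA\cong\CC^{(d+2)n}$ be the space of triples $(A,B,D)$, where $A$ and $D$ are monic polynomials of degree $n$, and $B$ is a $d$-tuple of polynomials of degree less than $n$. Then
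\begin{equation}\label{e:Y}
Y(P)=\{(A,B,D)\in\bA\mid AD-B\cdot B=P\}.
\end{equation}
A triple corresponds to the subscheme $\{A(t)=0,\ b=B(t)\}$ of $E$. We take \eqref{e:Y} as the definition. For $d=2$ it is the description in \cite{Man}.

\begin{lemma}
The map $(A,B,D)\mapsto AD-B\cdot B$ is a submersion over the monic polynomials with simple roots. Hence $Y(P)$ is smooth of dimension $dn$, and has a residue volume form which depends smoothly on $P$.
\end{lemma}

\begin{proof}
A common root of $A$, $D$ and the entries of $B$ would be a double root of $P$. So some linear combination of $D$ and the entries of $B$ is prime to $A$. It follows that the derivative $D\dot A-2B\cdot\dot B+A\dot D$ takes all values modulo $A$. The last term supplies all multiples of $A$ of degree less than $2n$.
\end{proof}

For a disc $W$, let $Y(P)_W$ be the open set on which all roots of $A$ lie in $W$. The next lemma is our substitute for the operation of adjoining arcs in \cite[Section 3.2]{MS}.

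\begin{lemma}\label{l:factor}
Let $W_1,\dots,W_r$ be disjoint discs, and let $P=P_1\cdots P_r$, where $P_k$ is monic of degree $2n_k$ with roots in $W_k$. The subset of $Y(P)$ on which $A$ has $n_k$ roots in each $W_k$ is Runge. It is biholomorphic to $\prod_k Y(P_k)_{W_k}$, and the volume forms correspond up to homotopy.
\end{lemma}

\begin{proof}
Write $A=\prod A_k$ according to the positions of the roots. Choose a square root of $P/P_k$ on $W_k$, and let $B^{(k)}$ be the remainder of $B/\sqrt{P/P_k}$ modulo $A_k$. Then $A$ divides $B\cdot B+P$ if and only if each $A_k$ divides $B^{(k)}\cdot B^{(k)}+P_k$. This gives the biholomorphism. For fixed $A$, we have changed both the variables $B$ and the equations linearly. So the ratio of the volume forms is a function on the contractible space $\prod\Sym^{n_k}(W_k)$.

Let $C$ be a compact subset. On $C$, the roots of $A$ lie in a union $\Gamma$ of closed topological discs, one in each $W_k$. Given $t_0\notin\Gamma$, choose a polynomial $g$ with $|g|\le1$ on $\Gamma$ and $|g(t_0)|>1$. The regular functions $\sum_{A(t)=0}g(t)^m$, $m\ge1$, are bounded by $n$ on $C$, hence on its hull. So $t_0$ is not a root of $A$ anywhere on the hull. Now let $g$ approximate the characteristic function of one component of $\Gamma$. The function $\sum_{A(t)=0} g(t)$ shows that the number of roots in that component is constant on the hull.
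\end{proof}

\subsection{Product Lagrangians}
An arc $\alpha$ joining two roots of $P$, and avoiding the others, defines the sphere
\[
S_\alpha=\{(b,t)\mid t\in\alpha,\ b\in\sqrt{-P(t)}\,S^{d-1}\}\subset E,
\]
where $S^{d-1}\subset\RR^d$ is the unit sphere. It is Lagrangian for $|b|^2+|t|^2$ \cite[Section 6c]{KS}. Two such spheres are transverse over a common endpoint if the arcs leave it in different directions.

For a matching $\gamma$, let $L_\gamma\subset Y(P)$ consist of the subschemes with one point on each sphere $S_\alpha$, $\alpha\in\gamma$. If every arc lies in one of the discs of Lemma \ref{l:factor}, then $L_\gamma$ is the product of the corresponding submanifolds of the factors.

\begin{lemma}\label{l:common}
Given finitely many compact families of pairs $(P,\gamma)$, there is a potential on $\bA$ for which every $L_\gamma\subset Y(P)$ in these families is Lagrangian.
\end{lemma}

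\begin{proof}
Fix a Hermitian norm on polynomials of degree at most $2n$, and put
\[
\psi=\sum_{A(t)=0}\big(|t|^2+|B(t)|^2\big)+\|AD-B\cdot B\|^2 .
\]
This function is continuous on $\bA$. Where $A$ has simple roots, it is smooth and strictly plurisubharmonic, because the roots $t$, the values $B(t)$ and the polynomial $AD-B\cdot B$ together define an immersion. Hence $\psi$ is plurisubharmonic everywhere. On $Y(P)$ it induces the product K\"ahler form near $L_\gamma$.

Let $\rho\ge0$ be a potential on $\bA$. Let $\chi$ be a cut-off function, with compact support in the locus of simple roots, which equals $1$ near all the $L_\gamma$. For small $\epsilon>0$, the function $\psi+\epsilon(1-\chi)\rho$ is continuous, exhausting and strictly plurisubharmonic. Richberg's theorem \cite[Proposition 3.10]{CE} smooths it without changing it near the $L_\gamma$.
\end{proof}

Thus an isotopy of the plane, which may move the roots of $P$, gives admissible families.

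\subsection{Cohomology classes}\label{ss:dots}
Suppose that $P$ has real roots $t_1<\dots<t_{2n}$. The formula for $S_\alpha$, applied to the ray going vertically down from $t_j$, gives a properly embedded copy of $\RR^d$ in $E$. Let $x_j\in H^d(E)$ be its dual class.

The spheres over the segments $[t_j,t_{j+1}]$ form a basis of $H_d(E)$. Choose signs so that $x_j$ and $x_{j+1}$ agree on the $j$-th sphere. Then $\sum(-1)^jx_j=0$. Consider an arc in the upper half-plane from $t_j$ to $t_k$, with $j-k$ odd. On its sphere, $x_j$ and $x_k$ are generators and the other classes vanish. The relation shows that $x_j=x_k$ there.

Represent $x_j$ by a map from $E$ to a topological abelian group $K(\ZZ,d)$. Summing over the points of a subscheme, with multiplicities, defines a class in $H^d(Y(P))$ which we also call $x_j$. Its restriction to $L_\gamma$ is the sum of the pull-backs of the classes $x_j|_{S_\alpha}$.

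\section{Slides and the skein triangle}\label{s:four}

Both results of this section involve only two arcs. They are versions, in all dimensions, of \cite[Lemma 49]{SS06} and of the exact triangle of \cite{AS19}. As in \cite{SS06}, the local model is a bundle of $A_2$ Milnor fibres. Here it comes from Ferrari's solution of the quartic.

\subsection{The cubic resolvent}
Let $Q$ be a monic quartic with distinct roots $t_1,\dots,t_4$. On $Y(Q)$ write
\[
\tfrac12(A+D)=t^2-\tfrac12(t_1+\dots+t_4)\,t+u,\qquad \big(\tfrac12(A-D),B\big)=\xi t+\zeta ,
\]
with $u\in\CC$ and $\xi,\zeta\in\CC^{d+1}$. Define polynomials in $u$ by $\frac14(A+D)^2-Q=g_{11}t^2+2g_{12}t+g_{22}$. Then $g_{11}=2u+\mathrm{const}$, and
\[
Y(Q)=\{(\xi,\zeta,u)\mid \xi\cdot\xi=g_{11}(u),\ \ \xi\cdot\zeta=g_{12}(u),\ \ \zeta\cdot\zeta=g_{22}(u)\}.
\]
Let $R=g_{11}g_{22}-g_{12}^2$. This cubic vanishes at the points with $B=0$, that is, at the factorisations $Q=AD$. So its roots are
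\[
u_1=\tfrac12(t_1t_4+t_2t_3),\qquad u_2=\tfrac12(t_1t_3+t_2t_4),\qquad u_3=\tfrac12(t_1t_2+t_3t_4).
\]
We have
\begin{equation}\label{e:roots}
u_2-u_1=\tfrac12(t_2-t_1)(t_4-t_3),\qquad u_3-u_2=\tfrac12(t_3-t_2)(t_4-t_1).
\end{equation}
Also $g_{11}(u_1)=\frac14(t_1+t_4-t_2-t_3)^2$, and similarly at $u_2$ and $u_3$.

Over a disc $\Delta$ on which $g_{11}\ne0$, put $e=\xi/\sqrt{g_{11}}$ and $z=\sqrt{g_{11}}\,\zeta-g_{12}\,e$. This identifies $u^{-1}(\Delta)\subset Y(Q)$ with the part over $\Delta$ of
\[
Z=\{(e,z,u)\in\CC^{d+1}\times\CC^{d+1}\times\CC\mid e\cdot e=1,\ e\cdot z=0,\ z\cdot z=R(u)\}.
\]
For an arc $c\subset\Delta$ which joins two roots of $R$ and avoids the third, define
\[
\Sigma_c=\{(e,z,u)\in Z\mid u\in c,\ e\in S^d,\ z\in\sqrt{R(u)}\,S^d\}.
\]
This is an $S^d$-bundle over $S^d$, and it is Lagrangian for $|e|^2+|z|^2+|u|^2$. As a subset of $Y(Q)$ it depends only on $c$.

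\begin{lemma}\label{l:real}
Suppose that $t_1<t_2<t_3<t_4$ are real and $t_1+t_4\ne t_2+t_3$. For the matching $\gamma=\{[t_1,t_2],[t_3,t_4]\}$ we have $L_\gamma=\Sigma_{[u_1,u_2]}$.
\end{lemma}

\begin{proof}
Here $u_1<u_2<u_3$, and $g_{11}>0$ on $[u_1,\infty)$. At a real point of $Y(Q)$, the Cauchy--Schwarz inequality gives $R(u)\ge0$. So the real locus has two components: $\Sigma_{[u_1,u_2]}$, and a non-compact one over $[u_3,\infty)$. Since $-Q\ge0$ on the arcs of $\gamma$, all points of $L_\gamma$ are real. Being closed, connected and of full dimension, $L_\gamma$ is the compact component.
\end{proof}

\subsection{Standard position}
Take $t_1=-1$, $t_2=-\epsilon$, $t_3=\epsilon$ and $t_4=2$, with $\epsilon>0$ small. Then $u_1$ is near $-1$, both $u_2$ and $u_3$ are near $0$, and the zero of $g_{11}$ is near $-9/8$. Consider four matchings:
\begin{itemize}
\item $\gamma_0^{+}$ and $\gamma_0^-$ consist of $[t_2,t_3]$ and an arc from $t_1$ to $t_4$ in the upper, respectively lower, half-plane;
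\item $\gamma_1=\{[t_1,t_2],[t_3,t_4]\}$;
\item $\gamma_2$ is the image of $\gamma_1$ under the half twist along $[t_2,t_3]$.
\end{itemize}
Half twists are always anticlockwise. In the $u$-plane, let $c_0=[u_2,u_3]$ and $c_1=[u_1,u_2]$. Let $c_2$ be the image of $c_1$ under the half twist along $c_0$. We draw $c_2$ as a semicircle from $u_1$ to $u_3$, and fix a disc $\Delta$ which contains the three arcs and avoids the zero of $g_{11}$.

Now let $W$ be a very large disc in the $t$-plane. Add to each matching the same $n-2$ short real segments, lying in disjoint discs $W_k$ outside $W$. This replaces $Q$ by $P=Q\prod P_k$, with $P_k$ quadratic. Let $K$ be the product of the $n-2$ new spheres. By Lemma \ref{l:factor}, we can regard $\Sigma_j=\Sigma_{c_j}\times K$ as a submanifold of the Runge set
\begin{equation}\label{e:Omega}
\Omega=\big(u^{-1}(\Delta)\cap Y(Q)_W\big)\times\prod_kY(P_k)_{W_k}\ \subset\ Y(P).
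\end{equation}
The three $\Sigma_j$ are Lagrangian for the sum of the standard functions on the factors.

\begin{lemma}\label{l:compare}
Up to shift, $L_{\gamma_0^+}\cong\Sigma_0\cong L_{\gamma_0^-}$, $L_{\gamma_1}=\Sigma_1$ and $L_{\gamma_2}\cong\Sigma_2$.
\end{lemma}

\begin{proof}
The middle statement is Lemma \ref{l:real}. For the others we use paths of quartics $Q_s$, with arcs $c(s)$ which avoid the zero of $g_{11}$. The paths do not depend on $W$, so we may take $W$ large enough that $\Sigma_{c(s)}\subset Y(Q_s)_W$ throughout.

Each such family $\Sigma_{c(s)}\times K$ is admissible. Indeed, for fixed $s$ its hull lies in a set of the form \eqref{e:Omega}. The coordinates on that set depend holomorphically on $P$, so they extend to a neighbourhood of the hull in $\bA$. Lemma \ref{l:extend} then gives potentials for all nearby $s$.

First rotate $t_2$ and $t_3$ anticlockwise through $\pi$ about $0$. By \eqref{e:roots}, the points $u_2$ and $u_3$ make an anticlockwise half turn, while all the special points in the $u$-plane move by $O(\epsilon)$. Dragging the arcs along gives admissible families from $L_{\gamma_1}$ to $L_{\gamma_2}$ and from $\Sigma_1$ to $\Sigma_2$. They coincide at the start, so $L_{\gamma_2}\cong\Sigma_2$.

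Next put $t_2=m-\epsilon$ and $t_3=m+\epsilon$, and move $m$ from $0$ to $3$ through the lower half-plane. This deforms the first two arcs of $\gamma_0^+$ to the disjoint real segments $[t_1,t_4]$ and $[t_2,t_3]$. Throughout, the segment $[u_2,u_3]$ has length $3\epsilon$ and stays away from $u_1$, and $g_{11}$ is close to $9/4$ on it. At the end, the roots are in the order $t_1<t_4<t_2<t_3$. Lemma \ref{l:real}, with the roots relabelled, shows that the product Lagrangian then equals $\Sigma_{[u_2,u_3]}\times K$. Hence $L_{\gamma_0^+}\cong\Sigma_0$. For $\gamma_0^-$, use the upper half-plane.
\end{proof}

\subsection{The triangle in the model}

\begin{proposition}\label{p:model}
For suitable gradings there is an exact triangle $\Sigma_0\to\Sigma_1\to\Sigma_2\to\Sigma_0[1]$ over $\ZZ$. If $y_0$ is its first map, there is a homogeneous $y_0'\in HF^*(\Sigma_1,\Sigma_0)$ such that $y_0'y_0$ and $y_0y_0'$ are primitive classes of degree $d$.
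\end{proposition}

\begin{proof}
Indices are taken modulo $3$.

\emph{Step 1: the fibre.} Let $X=\{z\cdot z=R(u)\}\subset\CC^d\times\CC$, with potential $\phi_X=|z|^2+|u|^2$. Let $S_j\subset X$ be the sphere over $c_j$. Any two of these spheres meet transversely in one point. Use Floer data for which $CF^*(S_j,S_k)$ has rank one if $j\ne k$, and rank two if $j=k$. Let $y_j\in CF^*(S_j,S_{j+1})$ and $y_0'\in CF^*(S_1,S_0)$ be generators.

The sphere $S_2$ is isotopic to the Dehn twist of $S_1$ along $S_0$ \cite[Lemma 16.13]{Sei}. So, over any field, Seidel's exact triangle \cite[Theorem 17.16]{Sei} gives $S_2\cong\Cone(y_0)$. The other two maps of the triangle are non-zero, because the spheres are indecomposable. Hence we can grade the spheres so that $y_0,y_1,y_2$ have degrees $0,0,1$, and the twisted complex $S_0\to S_1\to S_2$ is contractible.

The endomorphisms of this twisted complex of degree $-1$ are the multiples of $y_2$. The differential of $y_2$ has diagonal entries $\pm\mu^3(y_{j+2},y_{j+1},y_j)$, so these are non-zero over every field. By Poincar\'e duality, so are the two products of $y_0$ and $y_0'$. Over $\ZZ$ we conclude:
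\begin{equation}\label{e:counts}
\mu^3(y_{j+2},y_{j+1},y_j)=\pm1,\qquad \mu^2(y_0',y_0)=\pm[\mathrm{pt}],\qquad \mu^2(y_0,y_0')=\pm[\mathrm{pt}].
\end{equation}

\emph{Step 2: the bundle.} The set $\Omega$ is also Runge in $\hat Z=Z\times\prod Y(P_k)$. The two volume forms on it are homotopic, by Lemma \ref{l:factor} and because $u^{-1}(\Delta)$ is simply connected. By Lemmas \ref{l:local} and \ref{l:deform}, we may work in $\hat Z$, with any potential for which the $\Sigma_j$ are Lagrangian.

Let $G=SO(d+1)^{n-1}$, $H=SO(d)^{n-1}$ and $M=G/H=(S^d)^{n-1}$. Let $H$ act on $X$ through its first factor. Each $Y(P_k)$ is an affine quadric, so
\[
\hat Z=G_\CC\times_{H_\CC}X,\qquad \Sigma_j=G\times_HS_j .
\]
Identify $G_\CC$ with $T^*G$ by the polar decomposition. K\"ahler reduction \cite{HHL} gives a potential on $\hat Z$ whose Liouville structure is the symplectic quotient of $T^*G\times X$ by $H$. The moment map vanishes on the $S_j$, so the $\Sigma_j$ are Lagrangian.

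Fix $m\in M$ and a connection on $G\to M$ which is flat near $m$. The connection identifies the quotient with the $X$-bundle $\pi\colon\hat Z\to T^*M$ associated to the pull-back of $G$. The Liouville form is $\lambda=\pi^*\lambda_{T^*M}+\lambda_X$, where $\lambda_X$ is extended by zero on horizontal vectors. Horizontal and vertical vectors are symplectically orthogonal. On horizontal vectors, $d\lambda$ is the canonical form plus the pairing of the moment map with the curvature, which is a $2$-form from $M$. Two consequences are:
\begin{itemize}
\item the Hamiltonian vector field of a function on $M$ is the horizontal lift of its Hamiltonian vector field on $T^*M$;
\item the Hamiltonian vector field of an $H$-invariant function on $X$ is vertical.
\end{itemize}

A metric on $M$ defines the Sasaki almost complex structure on $T^*M$. Let $J$ be the sum of its horizontal lift and the complex structure of $X$. Put $\psi=\frac12|p|^2+\phi_X$, where $p$ is the cotangent coordinate. Then $\pi$ is pseudo-holomorphic and $\lambda=-d\psi\circ J$. Fix a large regular value $r$ of $\phi_X$. After multiplying the metric on $M$ by a large constant, the curvature term is small on $U=\{\psi\le r\}$, so $d\lambda$ tames $J$ there. It follows that $\psi$ is $J$-plurisubharmonic on $U$, and that $U$ is a Liouville subdomain. By (F1), we may work in $U$.

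\emph{Step 3: Floer data.} Let $f$ be a perfect Morse function on $M$ with minimum at $m$. Let $w_{jk}\in\{1,2,3\}$ be congruent to $k-j$ modulo $3$. For the pair $(\Sigma_j,\Sigma_k)$, use the Hamiltonian $\epsilon(w_{jk}f+h_{jk})$, with a new small parameter $\epsilon$. Here $h_{jk}=0$ for $j\ne k$, and $h_{jj}$ is an $H$-invariant function on $X$ whose restriction to $S_j$ is Morse with two critical points.

A generator is a pair consisting of a critical point of $f$ and a generator in the fibre, and their degrees add. All Morse indices are multiples of $d$, so $\mu^1=0$. We write $y_j$ and $y_0'$ also for the corresponding generators over $m$.

Consider a strip or polygon whose input weights $w$ have sum at most $3$. Its output weight equals that sum. This class of polygons includes those in \eqref{e:counts}, and is closed under degeneration. For these polygons we use $J$, and consistent Hamiltonian terms $\epsilon(f\otimes\theta+h)$. Here $\theta$ is a closed $1$-form on the domain which vanishes along the boundary and equals $w\,dt$ on each end. The $1$-form $h$ takes values in $H$-invariant functions on $X$.

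Cut off all Hamiltonian terms near $\partial U$. For small $\epsilon$, no solution reaches the cut-off region. Otherwise, Gromov compactness as $\epsilon\to0$ would give a finite energy $J$-holomorphic strip or polygon reaching that region, with boundary on the $\Sigma_j$. This contradicts the maximum principle for $\psi$.

\emph{Step 4: solutions over $m$.} By Step 2, the projection of a solution to $T^*M$ satisfies Floer's equation for $\epsilon f\otimes\theta$, with boundary on the zero section. Since $\theta$ is closed, its energy is the difference of the actions at its ends. If all ends lie over $m$, this difference is zero, so the projection is constant. Thus all solutions with ends over $m$, including broken ones, lie in the fibre $\pi^{-1}(m)=X$.

Near that fibre, the equation is a product. Make a small generic perturbation of the Hamiltonian terms on $X$, pull it back to the product neighbourhood, and cut it off. By Gromov compactness, solutions with ends over $m$ stay where the equation is a product, so they still lie in the fibre.

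Their linearised operator is the sum of the operator in $X$ and the operator of the constant solution in $T^*M$. The latter has index zero, and the linearised energy identity shows that it is injective. So it is invertible for every domain. These solutions are therefore regular, and their signed count agrees with the count in $X$ up to an overall sign. A further small perturbation makes all the other moduli spaces regular without changing these counts. Hence \eqref{e:counts} computes the components over $m$ of the corresponding operations in $\hat Z$.

\emph{Step 5: conclusion.} The two products of $y_0$ and $y_0'$ have degree $d$ and each has a coefficient $\pm1$, so they are primitive. The only generator of $CF^0(\Sigma_j,\Sigma_j)$ lies over $m$, so $\mu^3(y_{j+2},y_{j+1},y_j)=\pm1$. The product $\mu^2(y_{j+1},y_j)$ has degree $1-|y_{j+2}|$, whereas $CF^*(\Sigma_j,\Sigma_{j+2})$ starts in degree $d-|y_{j+2}|$. So this product vanishes.

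Thus $\Sigma_0\to\Sigma_1\to\Sigma_2$ is a twisted complex. The differential of its endomorphism $y_2$ is triangular with diagonal entries $\pm1$. This endomorphism is both exact and invertible in cohomology, so the twisted complex is zero.
\end{proof}

\subsection{General matchings}
A \emph{slide} replaces one arc of a matching by another with the same endpoints, where the two arcs bound a bigon which contains exactly one other arc and is disjoint from the rest.

Let $\delta$ be an arc which joins endpoints of two different arcs of $\gamma$, and is otherwise disjoint from $\gamma$. Write $\sigma_\delta\gamma$ for the image of $\gamma$ under the half twist along $\delta$. Write $e_\delta\gamma$ for the matching in which those two arcs are replaced by $\delta$ and by a push-off of the path formed by all three arcs. The two possible push-offs differ by a slide.

\begin{corollary}\label{c:skein}
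Slides preserve the isomorphism class of $L_\gamma$ up to shift. For suitable gradings there is an exact triangle
\[
L_{e_\delta\gamma}\xrightarrow{\ y\ }L_\gamma\longrightarrow L_{\sigma_\delta\gamma}\longrightarrow L_{e_\delta\gamma}[1].
\]
Moreover, there is a homogeneous morphism $y'\colon L_\gamma\to L_{e_\delta\gamma}$ such that $yy'$ and $y'y$ are primitive of degree $d$.
\end{corollary}

\begin{proof}
An isotopy of the plane moves either configuration to standard position. Apply Lemmas \ref{l:deform}, \ref{l:common} and \ref{l:compare}, and Proposition \ref{p:model}.
\end{proof}

\section{The symplectic arc category}\label{s:arc}

From now on $P$ has real roots $t_1<\dots<t_{2n}$.

\subsection{Crossingless matchings}
Let $\fM$ be the set of matchings by semicircles in the upper half-plane. Let $o\in\fM$ be the one which joins $t_{2k-1}$ to $t_{2k}$ for all $k$. For $a,b\in\fM$, the union of $a$ and the reflection $\bar b$ consists of $c(a,b)$ circles. Put $\ell(a,b)=n-c(a,b)$.

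Call $b$ and $b'$ \emph{adjacent} if they differ in exactly two arcs. Then $b'$ is isotopic to $e_\delta b$ for some $\delta$, and $\ell(a,b')=\ell(a,b)\pm1$ for every $a$. If $b\ne a$, take a shortest arc of $a$ which is not in $b$. Its endpoints border a common region of $b$, and the neighbour of $b$ which contains it is closer to $a$. So $\ell$ is the distance in the adjacency graph, and this graph is bipartite. Moreover, $a$ and $b$ are joined by a shortest path which keeps their common arcs.

Let $\Lambda(a,b)$ be the free graded commutative ring with one generator of degree $d$ for each circle of $a\cup\bar b$, modulo the squares of the generators. Write $x_j$ for the generator of the circle through $t_j$. For odd $d$ this is an exterior algebra. For distinct generators $x,x'$, the two elements
\begin{equation}\label{e:ann}
x-x'\qquad\text{and}\qquad x+(-1)^dx'
\end{equation}
generate each other's annihilators. Each of these ideals is a direct summand, as an abelian group, of half the total rank.

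By Section \ref{ss:dots}, $H^*(L_a)=\Lambda(a,a)$. Let $\cA$ be the graded category with objects $\fM$ and morphisms $\cA(a,b)=HF^*(L_a,L_b)$. By (F3), the classes $x_j$ make $\cA(a,b)$ a module over $\Lambda(a,b)$.

\begin{proposition}\label{p:arc}
The module $\cA(a,b)$ is free over $\Lambda(a,b)$ on one homogeneous generator $1_{ab}$. Let $b,b'$ be adjacent, and let $x,x'$ be the classes of the two arcs of $b$ which are not in $b'$. Then
\begin{align}
1_{b'b}\,1_{bb'}&=\pm\big(x+(-1)^dx'\big),\label{e:back}\\
1_{bb'}\,1_{ab}&=\pm1_{ab'}\qquad\text{if }\ell(a,b')=\ell(a,b)+1.\label{e:forward}
\end{align}
For adjacent matchings, the morphisms $y,y'$ of Corollary \ref{c:skein} are these generators, up to sign.
\end{proposition}

\begin{proof}
We can pass from $b$ to $\bar b$ by slides, reflecting the arcs from the outermost inwards. The Lagrangians $L_a$ and $L_{\bar b}$ meet transversely in $2^{c(a,b)}$ points. So $\cA(a,b)$ is the cohomology of a free complex of that rank.

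For adjacent $b,b'$, Corollary \ref{c:skein} gives $v\in\cA(b,b')$ and $v'\in\cA(b',b)$ such that $v'v$ is primitive of degree $d$. An arc of $b'$ joins endpoints $t_j,t_k$ of the two arcs of $b$. So $x_j-x_k$ vanishes on $L_{b'}$, and therefore annihilates $v'v$. By \eqref{e:ann}, $v'v=\pm(x+(-1)^dx')$.

Now fix $a$, and argue by induction on the distance from $a$, starting with $1_{aa}=\id$. Suppose that $\cA(a,b)$ is free on $1_{ab}$, and that $\ell(a,b')=\ell(a,b)+1$. Then $x$ and $x'$ lie on different circles of $a\cup\bar b$. The composite
\[
\cA(a,b)\xrightarrow{\ v\ }\cA(a,b')\xrightarrow{\ v'\ }\cA(a,b)
\]
has kernel generated by $x-x'$, and its image is a direct summand of rank $2^{c(a,b')}$. By the first paragraph, the middle group must be free of exactly that rank. Hence $v'$ is injective. Since the image of the composite is a direct summand, $v$ is surjective.

So $\cA(a,b')$ is free over $\Lambda(a,b)/(x-x')=\Lambda(a,b')$ on the generator $v1_{ab}$. A homogeneous generator is unique up to sign. Taking $a=b$ shows that $v=\pm1_{bb'}$, and likewise $v'=\pm1_{b'b}$. The formulae follow.
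\end{proof}

We call $1_{bb'}$ a \emph{saddle} when $b$ and $b'$ are adjacent. The proof shows that post-composition with a saddle is either surjective or split injective. By \eqref{e:forward}, $1_{ab}$ is the product of the saddles along any shortest path, up to sign.

\subsection{Formality and rigidity}
From now on, assume that $d\ge2n+2$.

\begin{lemma}\label{l:formal}
The $A_\infty$-category spanned by the $L_a$, $a\in\fM$, is quasi-isomorphic to $\cA$. Any $A_\infty$-endofunctor of $\cA$ whose linear term is the identity is isomorphic to the identity.
\end{lemma}

\begin{proof}
Give the product of $1_{ab}$ with $m$ classes $x_j$ the \emph{weight} $\ell(a,b)+2m$. Non-zero elements have weight between $0$ and $2n$, and only the multiples of identities have weight $0$.

Put $k_a=|1_{oa}|-\frac d2\ell(o,a)$. By \eqref{e:forward}, a saddle $1_{ab}$ pointing away from $o$ has degree $\frac d2+k_b-k_a$. By \eqref{e:back}, so does a saddle pointing towards $o$. Hence an element of $\cA(a,b)$ of weight $w$ has degree $\frac d2w+k_b-k_a$.

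Consider a non-zero normalised Hochschild cochain with $k$ inputs and degree $e-k$, where $e\in\{1,2\}$ and $k>e$. Take homogeneous inputs on which it does not vanish. Since the adjacency graph is bipartite, the total input weight exceeds the output weight by an even number $2r$. Comparing degrees gives $k-e=dr$, so $r\ge1$. Each input has weight at least $1$, so $2r\ge k-2n$. Therefore
\[
d-1\le(d-2)r+e\le2n,
\]
which is a contradiction.

So Hochschild cohomology vanishes in these bidegrees. For $e=2$, they contain the successive obstructions to removing the higher products of a minimal model. For $e=1$, they contain the obstructions to removing the higher terms of a functor by homotopies. This is Kadeishvili's argument \cite{Kad}, which involves no division.
\end{proof}

Fix $1\le i<2n$. Let $\fM_i\subset\fM$ consist of the matchings which join $t_i$ to $t_{i+1}$.

\begin{lemma}\label{l:rigid}
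Let $\Theta$ be an $A_\infty$-autoequivalence of $\cA$ which fixes every object. Suppose that its linear term fixes $x_j\in\cA(a,a)$ for all $a$ and all $j\ne i,i+1$. Then $\Theta$ is isomorphic to the identity.
\end{lemma}

\begin{proof}
We have $\Theta^1(1_{ab})=s_{ab}1_{ab}$ for signs $s_{ab}$. If $a\notin\fM_i$, each arc of $a$ has an endpoint other than $t_i,t_{i+1}$, so $\Theta^1$ is the identity on $\cA(a,a)$.

Let $a,b$ be adjacent. At least one of the two products of $1_{ab}$ and $1_{ba}$ is fixed by $\Theta^1$. This is clear if $a$ or $b$ lies outside $\fM_i$, and follows from \eqref{e:back} otherwise. So $s_{ab}=s_{ba}$, and both products are fixed.

If $a\in\fM_i$, choose a neighbour outside $\fM_i$. The corresponding product in $\cA(a,a)$ is $\pm(x_i\pm x_k)$ with $k\ne i,i+1$, so $x_i$ is fixed too. Finally, \eqref{e:forward} and $s_{ab}=s_{ba}$ give $s_{ab}=s_{oa}s_{ob}$ for all saddles. So $\Theta^1$ is conjugation by the automorphisms $s_{oa}\id_a$. Now apply Lemma \ref{l:formal}.
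\end{proof}

\section{Half twists}\label{s:braid}

We construct analogues of Khovanov's cup and cap functors \cite{Kh02} inside $\cA$. In this way we never need to determine the signs in Proposition \ref{p:arc}. We adjoin shifts and finite direct sums to all graded categories, and use the Koszul sign rule.

\subsection{Cups and caps}
For $b,b'\in\fM_i$, let $\cB(b,b')$ be the span of the products of $1_{bb'}$ with monomials in the $x_j$, $j\ne i,i+1$. Any two elements of $\fM_i$ are joined by a shortest path in $\fM_i$. So Proposition \ref{p:arc} shows that $\cB$ is a subcategory of $\cA$. We have
\[
\cA(b,b')=\cB(b,b')\oplus x_i\,\cB(b,b').
\]
Define $\tr(g+x_ig')=g'$. This is a map of $\cB$-bimodules of degree $-d$.

For $a\in\fM$, define an object $\cap a$ of $\cB$ and a morphism $\varepsilon_a\colon\cap a\to a$ of degree zero, as follows.
\begin{itemize}
\item If $a\notin\fM_i$, let $a'$ be its unique neighbour in $\fM_i$. Let $\cap a$ be the appropriate shift of $a'$, and put $\varepsilon_a=1_{a'a}$.
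\item If $a\in\fM_i$, put $\cap a=a\oplus a[-d]$ and $\varepsilon_a=(\id,x_i)$.
\end{itemize}

\begin{lemma}\label{l:adjoint}
For $a\in\fM$ and $b\in\fM_i$, the following maps are bijective:
\[
\cB(b,\cap a)\to\cA(b,a),\quad g\mapsto\varepsilon_ag;\qquad\qquad \cA(a,b)\to\cB(\cap a,b),\quad h\mapsto\tr(h\varepsilon_a).
\]
\end{lemma}

\begin{proof}
For $a\in\fM_i$ this follows from the definitions and $x_i^2=0$. Let $a\notin\fM_i$. Passing from $a'\cup\bar b$ to $a\cup\bar b$ merges the small circle through $t_i$ into another circle. So $\ell(a,b)=\ell(a',b)+1$, and the subring of $\Lambda(a',b)$ generated by the other circles maps isomorphically to $\Lambda(a,b)$. This proves the first claim. It also shows that each $h\in\cA(a,b)$ is uniquely of the form $g1_{aa'}$, with $g\in\cB(a',b)$. By \eqref{e:back}, $\tr(g1_{aa'}1_{a'a})=\pm g$.
\end{proof}

The first bijection makes $\cap$ a functor, right adjoint to the inclusion $\cup\colon\cB\to\cA$. The second makes it left adjoint as well, up to shift. So $U_i=\cup\cap$ is self-adjoint up to shift. It has a counit $\varepsilon\colon U_i\to\id$ of degree $0$, and a unit $\eta\colon\id\to U_i$ of degree $d$, characterised by $\tr(\eta_a\varepsilon_a)=\id$. If $a\notin\fM_i$, then $\eta_a$ is a saddle up to sign. If $a\in\fM_i$, then $\varepsilon_a$ is split surjective and $\eta_a$ is split injective.

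The morphism $U_i(h)$ is the unique one in $\cB$ with $\varepsilon\,U_i(h)=h\,\varepsilon$. Hence
\begin{equation}\label{e:dots}
U_i(x_j)=x_j\ \ (j\ne i,i+1),\qquad U_i(x_i)=U_i(x_{i+1}),\qquad x_i=x_{i+1}\ \text{ on }U_ia .
\end{equation}
If $a\in\fM_i$, then $U_i(x_i)$ maps the summand $a$ of $U_ia$ isomorphically to the summand $a[-d]$.

Let $\Psi_i=\Cone(\varepsilon\colon U_i\to\id)$, a dg endofunctor of $\Tw\cA$.

\begin{lemma}\label{l:ff}
The functor $\Psi_i$ is cohomologically fully faithful.
\end{lemma}

\begin{proof}
For $a,b\in\fM$, the complex $\hom(\Psi_ia,\Psi_ib)$ is
\[
\cA(a,U_ib)\longrightarrow\cA(a,b)\oplus\cB(\cap a,\cap b)\oplus x_i\,\cB(\cap a,\cap b)\longrightarrow\cA(U_ia,b).
\]
By Lemma \ref{l:adjoint}, the first term maps isomorphically to the third summand, and the second summand maps isomorphically to the last term. So the cohomology lies in the middle, and projects isomorphically to $\cA(a,b)$. The map induced by $\Psi_i$ is a section of this projection.
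\end{proof}

\subsection{Comparison with geometry}
Let $\sigma_i$ be the half twist along $[t_i,t_{i+1}]$. Let $\cF$ be the category spanned by the Lagrangians of a finite set of matchings. We take this set to contain $\fM$ and all other matchings that occur in the next proof. By Lemma \ref{l:formal}, we may regard $\Tw\cA$ as a full subcategory of $\Tw\cF$.

\begin{proposition}\label{p:braid}
For a positive word $\beta=\sigma_{i_1}\cdots\sigma_{i_N}$, we have $L_{\beta o}\cong\Psi_{i_1}\cdots\Psi_{i_N}(o)$ up to shift.
\end{proposition}

\begin{proof}
It suffices to show that if $L_\gamma\cong C\in\Tw\cA$, then $L_{\sigma_i\gamma}\cong\Psi_iC$ up to shift. Apply Lemma \ref{l:deform} to the isotopy which performs the half twist. We obtain a cohomologically fully faithful functor $\Phi$, from the subcategory with objects $L_\gamma$ and $L_a$ $(a\in\fM)$ to $\cF$. It sends these objects to $L_{\sigma_i\gamma}$ and $L_{\sigma_ia}$. So $L_{\sigma_i\gamma}\cong\Phi C$, and we must compare $\Phi|_{\cA}$ with $\Psi_i$.

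If $a\notin\fM_i$, Corollary \ref{c:skein} and Proposition \ref{p:arc} give $\Phi a\cong\Cone(1_{a'a})=\Psi_ia$ up to shift. If $a\in\fM_i$, both $\Phi a$ and $\Psi_ia$ are isomorphic to shifts of $a$. Both functors are fully faithful, and each $\cA(a,b)$ is non-zero and bounded. So the shift is independent of $a$, and we absorb it in $\Phi$. By Lemma \ref{l:ff}, we then have $\Phi|_{\cA}\cong\Psi_i\Theta$ for an autoequivalence $\Theta$ of $\cA$ which fixes the objects.

Let $j\ne i,i+1$. The isotopy is supported in a disc which misses the ray below $t_j$, so it preserves the class $x_j$. By Lemma \ref{l:deform}, $\Phi$ sends $x_j\in\cA(a,a)$ to the endomorphism of $\Phi a$ induced by $CO(x_j)$.

Hochschild cocycles extend to twisted complexes, and the endomorphisms they induce commute with isomorphisms. So we may compute this endomorphism on the two-term complex $\Psi_ia$. Its diagonal entries are $x_j$. Its off-diagonal entry comes from the length one term of $CO(x_j)$, which has degree $d-1$. That term vanishes on $\cA$, because all degrees in a given $\cA(a,b)$ are congruent modulo $d$. By \eqref{e:dots}, the endomorphism is therefore $\Psi_i(x_j)$.

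So $\Theta^1$ fixes $x_j$, and Lemma \ref{l:rigid} gives $\Theta\cong\id$.
\end{proof}

\section{From Floer cohomology to Khovanov homology}\label{s:cube}

By an isotopy of the plane, we may assume that $(\gamma,\gamma')=(o,\beta o)$ for a braid $\beta$. The full twist fixes every matching up to isotopy, so we may take $\beta$ to be a positive word. The link $\kappa$ is the plat closure of $\beta$. With our convention on overpasses, each letter is a crossing whose $0$-resolution is a cup and a cap, and whose $1$-resolution is the identity. By Proposition \ref{p:braid}, $HF^*(L_\gamma,L_{\gamma'})$ is, up to shift, the cohomology of
\begin{equation}\label{e:cube}
\hom_{\Tw\cA}\big(o,\Psi_{i_1}\cdots\Psi_{i_N}o\big).
\end{equation}
This is the total complex of a cube. We identify its vertices, its edges and its signs in turn.

\subsection{Vertices and edges}
To control the signs we embed the cube in a larger one. Choose $m\ge3$ such that $\beta$ is a subword of
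\[
(\sigma_2\sigma_4\cdots\sigma_{2n-2})\,(\sigma_1\sigma_3\cdots\sigma_{2n-1}\cdot\sigma_2\sigma_4\cdots\sigma_{2n-2})^{m-1}.
\]
A \emph{state} $s$ resolves each letter $\sigma_i$ of this long word, either as a cup and a cap or as the identity. After plat closure it gives $c(s)$ circles. Replacing the letter by $U_i$ or $\id$, respectively, gives a functor $U_s$. Put $C(s)=\cA(o,U_so)$.

For a crossing $p$, let $s^p$ be the state obtained by changing the resolution at $p$. Applying $\varepsilon$ or $\eta$ at that letter gives a map
\[
f_{s,p}\colon C(s)\to C(s^p).
\]
The cube \eqref{e:cube} consists of the states in which all the extra letters are resolved as identities, with the maps of type $\varepsilon$ and the usual cube signs.

Inserting $x_j$ between two letters, or at either end, defines an operator of degree $d$ on $C(s)$. We call it a \emph{dot}, and picture it on the $j$-th strand at that level. Dots square to zero. By naturality, they graded commute with each other and with the maps $f_{s,p}$. For the same reason, the maps at two different crossings commute, except that two maps of type $\eta$ commute up to the sign $(-1)^d$.

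By \eqref{e:dots}, and the relations $x_{2k-1}=x_{2k}$ on $o$, a dot depends only on the circle of $s$ on which it lies. So $C(s)$ is a module over the ring $\Lambda(s)$, defined from the circles of $s$ in the same way as $\Lambda(a,b)$.

\begin{lemma}\label{l:edges}
The module $C(s)$ is free over $\Lambda(s)$ on a homogeneous generator $1_s$. If $p$ merges two circles of $s$, then $f_{s,p}(1_s)=\pm1_{s^p}$. If $p$ splits a circle into circles with dots $x,x'$, then $f_{s,p}(1_s)=\pm(x+(-1)^dx')1_{s^p}$.
\end{lemma}

\begin{proof}
Apply the letters of $s$ to $o$ one at a time. At each stage we have a sum of shifted copies of a single matching. A letter which closes off a circle doubles the number of copies. By the remark after \eqref{e:dots}, the dot on that circle maps one half isomorphically to the other. With Proposition \ref{p:arc}, this shows that $C(s)$ is cyclic over $\Lambda(s)$ and has rank $2^{c(s)}$. So it is free.

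By self-adjointness, we can move the letters to the left of $p$ into the first argument of $\cA$. Then $f_{s,p}$ becomes, up to signs, a direct sum of copies of a single map between $\cA(a,U_ib)$ and $\cA(a,b)$, given by $\varepsilon_b$ or $\eta_b$. So $f_{s,p}$ is surjective or split injective.

For a merge the rank drops, so the map is surjective and sends generator to generator. For a split, the image is a direct summand of half the rank, and it is annihilated by $x-x'$. By \eqref{e:ann}, it is the submodule generated by $(x+(-1)^dx')1_{s^p}$.
\end{proof}

\subsection{Signs}
Suppose that $d$ is odd. We recall the construction of \cite[Section 1]{ORS}. A state is assigned the exterior algebra $\Lambda(s)$. The map $F_{s,p}$ of a merge is the quotient map. The map of a split is $\omega\mapsto(x-x')\wedge\tilde\omega$, where $\tilde\omega$ is any lift of $\omega$. The order of $x$ and $x'$ is fixed by an orientation of the surgery arc. We choose such an orientation for each of the two resolutions of each crossing.

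Let $(s;p,q)$ be the square with initial state $s$ in which $p$ and $q$ are changed. It is a \emph{ladybug} if the two surgery arcs have their ends interlaced on one circle of $s$. Both composites around a ladybug vanish, and it is given a type $X$ or $Y$ according to the orientations. Every other square has non-zero composites. It has type $C$ if they agree, and type $A$ if they are opposite. We need two results.
\begin{itemize}
\item Every three-dimensional cube has an even number of faces whose type is $A$ or $X$ \cite[Lemma 2.1]{ORS}.
\item Choose signs on the edges of the cube of a link diagram. Suppose that their product is $+1$ exactly on the squares of types $A$ and $X$, or exactly on those of types $A$ and $Y$. Then the resulting complex computes $Kh_{\odd}$ \cite[Theorem 1.3]{ORS}. For the agreement of the two choices, see also \cite{Put}.
\end{itemize}
The equation $\partial^2=0$ puts no condition on the signs around a ladybug. We have to determine them in another way.

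Let $h(s)$ be the number of letters resolved as identities. Multiply the action of each dot on $C(s)$ by $(-1)^{\lfloor(c(s)+h(s))/2\rfloor}$. This sign changes exactly along the splits of type $\varepsilon$ and the merges of type $\eta$. Originally, maps of type $\varepsilon$ commuted with the dots, and maps of type $\eta$ anticommuted with them. So now all merges commute with the dots, and all splits anticommute with them. Identify $C(s)$ with $\Lambda(s)$ using the new action and the generator $1_s$. Lemma \ref{l:edges} gives
\[
f_{s,p}=e(s,p)\,F_{s,p},\qquad e(s,p)=\pm1 .
\]

Define $\chi(s;p,q)$ to be the product of the following signs:
\begin{itemize}
\item the four signs $e$ on the edges of the square;
\item $-1$ if the square has type $A$ or $X$;
\item $-1$ if the maps at $p$ and at $q$ both have type $\eta$.
\end{itemize}
The commutation rule for the maps $f$ shows that $\chi=1$ on every square which is not a ladybug. Moreover, the product of $\chi$ over the faces of any cube $(s;p,q,r)$ is $1$. Indeed, each edge lies on two faces, the second sign occurs an even number of times, and the third is the same on opposite faces.

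\begin{lemma}\label{l:ladybug}
The function $\chi$ takes the same value on all ladybugs.
\end{lemma}

\begin{proof}
Let $(s;p,q)$ be a ladybug, and let $r$ be a third crossing. We use two moves.
\begin{enumerate}
\item Suppose that $r$ is a merge in $s$. Then $(s^r;p,q)$ is a ladybug. All four $r$-edges of the cube $(s;p,q,r)$ are merges, so no other face is a ladybug. Hence $\chi(s^r;p,q)=\chi(s;p,q)$.
\item Suppose that $(s;p,r)$ is also a ladybug. The arcs $q$ and $r$ lie on the same side of the circle, so they are not interlaced. Each of the three faces based at $s^p$, $s^q$ and $s^r$ has a merge among its two initial edges. So again exactly two faces are ladybugs, and $\chi(s;p,r)=\chi(s;p,q)$.
\end{enumerate}

In the plat closure of the long word, shade the regions between strands $2k-1$ and $2k$. The Tait graph $\Gamma$ of this shading is the $n\times m$ rectangular grid. It is simple and $2$-connected, and it is not a cycle. Crossings are edges of $\Gamma$, and states are spanning subgraphs. The circles of a state bound a regular neighbourhood of the subgraph, so the states with one circle are the spanning trees. Since $\Gamma$ is connected, every other state has a merge. By (1), it suffices to consider ladybugs based at spanning trees.

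The ladybugs based at a tree $T$ are the pairs $p\in T$, $q\notin T$ such that $p$ lies on the cycle of $T+q$. These pairs define a graph on the set of edges of $\Gamma$, and we claim that it is connected. Otherwise the cycle space of $\Gamma$ would split along a partition of the edges, so that every simple cycle lay in one part. But any two edges of a $2$-connected graph lie on a common simple cycle. By (2), all ladybugs based at $T$ therefore have a common value $\chi(T)$.

Any two spanning trees are joined by a sequence of exchanges. An exchange replaces $S-p$ by $S-q$, where $S$ is a connected spanning subgraph with a single cycle, and $p,q$ lie on that cycle.

Suppose first that the cycle misses a vertex. Then $S$ has a vertex of valence one. Let $v$ be the edge of $S$ at this vertex, and let $w$ be another edge of $\Gamma$ there. The arc $v$ cuts off a piece of a circle of $S$ which contains exactly one end of $w$. The other end of $w$ is on the same circle, since each face of $S$ has connected boundary. So $(S;v,w)$ is a ladybug. Both $p$ and $q$ are merges in $S$, and (1) gives $\chi(S-p)=\chi(S-q)$.

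Otherwise $S$ is a cycle through all the vertices. Choose an edge $r\notin S$. Its endpoints divide $S$ into two paths, each of length at least two. If $p$ and $q$ lie on different paths, then
\[
S-p,\qquad S-p-q+r,\qquad S-q
\]
are related by two exchanges of the first kind. If they lie on the same path, compare both with an edge of the other path. So $\chi(T)$ is independent of $T$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $d$ be even. By Lemma \ref{l:edges}, the edge maps of \eqref{e:cube} are Khovanov's maps up to sign. Khovanov's maps commute, and all their composites around squares are non-zero over $\ZZ$. So the signs have product $-1$ around every square. Any two such choices of signs differ by a coboundary, so \eqref{e:cube} is isomorphic to the Khovanov complex.

Let $d$ be odd. The edge maps of \eqref{e:cube} are the maps $F_{s,p}$, multiplied by $e(s,p)$ and by the usual cube signs. The cube signs have product $-1$ around each square, and no map of type $\eta$ occurs. So the total product around a square is $\chi$ for types $A$ and $X$, and $-\chi$ for types $C$ and $Y$. By Lemma \ref{l:ladybug}, it is $+1$ exactly on types $A$ and $X$, or exactly on types $A$ and $Y$. In either case \eqref{e:cube} computes $Kh_{\odd}(\kappa;\ZZ)$.

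Finally, each edge map raises both the Floer degree and $i-dj/2$ by $1$, and each dot raises both by $d$. Every vertex is generated by the dots from one element, and every edge map is non-zero. So the two gradings differ by a constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab1} M. Abouzaid, \emph{Symplectic topology and Khovanov homology}, lecture abstract, Institute for Pure and Applied Mathematics, \texttt{www.ipam.ucla.edu/abstract/?tid=14415}.

\bibitem{Ab2} M. Abouzaid, \emph{Towards a symplectic model of odd Khovanov homology}, lecture at the Isaac Newton Institute, 13 April 2017.

\bibitem{ASe} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem{AS16} M. Abouzaid and I. Smith, \emph{The symplectic arc algebra is formal}, Duke Math. J. 165 (2016).

\bibitem{AS19} M. Abouzaid and I. Smith, \emph{Khovanov homology from Floer cohomology}, J. Amer. Math. Soc. 32 (2019).

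\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, American Mathematical Society, 2012.

\bibitem{CHT} V. Colin, K. Honda and Y. Tian, \emph{Applications of higher-dimensional Heegaard Floer homology to contact topology}, J. Topol. 17 (2024).

\bibitem{Dae} A. Daemi, \emph{Abelian gauge theory, knots and odd Khovanov homology}, preprint, 2015.

\bibitem{DW} J.-M. Droz and E. Wagner, \emph{Grid diagrams and Khovanov homology}, Algebr. Geom. Topol. 9 (2009).

\bibitem{ENW} J. N. Eberhardt, G. Naisse and A. Wilbert, \emph{Real Springer fibers and odd arc algebras}, J. Lond. Math. Soc. 103 (2021).

\bibitem{HHL} P. Heinzner, A. Huckleberry and F. Loose, \emph{K\"ahlerian extensions of the symplectic reduction}, J. Reine Angew. Math. 455 (1994).

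\bibitem{Hor} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem{Kad} T. Kadeishvili, \emph{The structure of the $A(\infty)$-algebra, and the Hochschild and Harrison cohomologies}, Trudy Tbiliss. Mat. Inst. Razmadze 91 (1988).

\bibitem{Kh00} M. Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. 101 (2000).

\bibitem{Kh02} M. Khovanov, \emph{A functor-valued invariant of tangles}, Algebr. Geom. Topol. 2 (2002).

\bibitem{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).

\bibitem{LS} E. LePage and V. Shende, \emph{Aganagi\'c's invariant is Khovanov homology}, preprint, 2025.

\bibitem{MS} C. Y. Mak and I. Smith, \emph{Fukaya--Seidel categories of Hilbert schemes and parabolic category $\mathcal{O}$}, J. Eur. Math. Soc. 24 (2022); arXiv:1907.07624.

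\bibitem{Man} C. Manolescu, \emph{Nilpotent slices, Hilbert schemes, and the Jones polynomial}, Duke Math. J. 132 (2006).

\bibitem{ORS} P. Ozsv\'ath, J. Rasmussen and Z. Szab\'o, \emph{Odd Khovanov homology}, Algebr. Geom. Topol. 13 (2013).

\bibitem{Put} K. Putyra, \emph{A $2$-category of chronological cobordisms and odd Khovanov homology}, Banach Center Publ. 103 (2014).

\bibitem{QY} H. Qiu and F. Ye, \emph{Monopole triangle over integers}, arXiv:2606.29882.

\bibitem{SSS} S. Sarkar, C. Scaduto and M. Stoffregen, \emph{An odd Khovanov homotopy type}, Adv. Math. 367 (2020).

\bibitem{Sca} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).

\bibitem{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{SS06} P. Seidel and I. Smith, \emph{A link invariant from the symplectic geometry of nilpotent slices}, Duke Math. J. 134 (2006).

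\bibitem{Yuan} T. Yuan, \emph{A link invariant from higher-dimensional Heegaard Floer homology}, arXiv:2309.13241.

\end{thebibliography}

\end{document}
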